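\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Gen}{\on{Gen}}
\newcommand{\ad}{\on{ad}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\red}{\on{red}}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CU}{\mathcal U}
\newcommand{\CS}{\mathcal S}
\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bm}{\mathbf m}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\sa}{\mathsf a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Macdonald polynomials and a mass formula for $G$-bundles on surfaces}
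\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simple group, and let $D$ be a normal crossing curve over a finite field, lying on a regular surface of equal or mixed characteristic. We count the modifications of a $G$-bundle along $D$ by their second Chern class. We prove an analogue of the Siegel mass formula: the average of this count over all bundles with a given restriction to $D$ is obtained by gluing Eisenstein series on the components of $D$, with a value of a Macdonald polynomial at every node. For the resolution of any rational surface singularity this gives the exact number of $G$-bundles trivialized off the exceptional curve. The answer is the untruncated state sum of refined Chern--Simons theory on the link. The same sum gives the average count for every singularity whose link is a rational homology sphere. After normalization it is a topological invariant of the link, and for simply laced $G$ it determines the Witten--Reshetikhin--Turaev invariants.
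\end{abstract}
\maketitle

\section{Introduction}

\subsection{Bundles on surfaces and double affine algebras}
Feigin, Finkelberg, Negut and Rybnikov~\cite{ffnr} showed that Hecke correspondences between affine Laumon spaces give an action of an affine Yangian. They deduced a description of the cohomology of these spaces, and of the moduli spaces of framed sheaves on the plane. This is one instance of a general expectation, going back to~\cite{gkv,vw,k1}, that $G$-bundles on an algebraic surface are governed by affine and double affine algebras. The method of~\cite{ffnr} needs $G=GL_n$, where torsion free sheaves provide smooth partial compactifications. It also needs a torus action on the surface.

We solve an enumerative form of the problem in which neither is available. Let $G$ be any split simple group, $S$ a regular surface, and $D\subset S$ a proper normal crossing curve over a finite field $k$. A {\em modification} of a $G$-bundle $\CF$ is a $G$-bundle $\CE$ identified with $\CF$ away from $D$. We study the series
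$$Z(\CF)=\sum_\CE v^{\,c_2(\CE)-c_2(\CF)}.$$
It was introduced by M.~Kapranov~\cite{k1} for smooth irreducible $D$, as the contribution of $D$ to the Vafa--Witten partition function. He interpreted it as an Eisenstein series of the loop group and computed it for $D=\BP^1$.

\subsection{The mass formula}
In general $Z(\CF)$ depends on the infinitesimal neighbourhoods of $D$. Following the theory of quadratic forms, we put two bundles in the same {\em genus} if they agree on the reduced curve $D$. Our main result (Theorem~\ref{main}) computes the average of $Z(\CF)$ over any genus. The bundle on $D$, the genera of the components and the dual graph are arbitrary, and $S$ may have mixed characteristic. Each component of $D$ contributes values of its zeta function and a sum over parabolic reductions. Each node contributes a value of a Macdonald polynomial of the dual root system, with parameters
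$$t=|k|^{-1},\qquad q=v\,|k|^{h^\vee}.$$
Thus the kernel $P_\mu(q^{-\lambda}t^{-\rho})$ of Macdonald theory measures the interaction of two Hecke modifications along transversal curves (Proposition~\ref{node}).

\subsection{Surface singularities and Chern--Simons theory}
Let $S$ resolve a normal singularity, with $D$ a tree of rational curves. The average over the trivial genus is then an explicit sum $Z_\Gamma(q,t)$ over the colourings of the dual graph $\Gamma$ by dominant coweights (Theorem~\ref{tree}). Its weights are those of refined Chern--Simons theory~\cite{as}. For a rational singularity the trivial genus has one class, so $Z_\Gamma$ counts the $G$-bundles on $S$ trivialized off $D$ exactly (Theorem~\ref{rational}). After normalization $Z_\Gamma$ depends only on the link of the singularity (Theorem~\ref{invariance}). For simply laced $G$, the radial limits of its specialization $t=q$ give the Witten--Reshetikhin--Turaev invariants of the link (Theorem~\ref{wrt}).

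Relations between instanton counting and three-dimensional theories were proposed by physicists. See~\cite{ggp} for plumbings, and~\cite{asc,kss} for Macdonald sums attached to line bundles over a curve. Our results concern numbers of points; we do not compute cohomology groups. When a genus has several classes, we obtain only the average.

\subsection{Sources of the method}
The global part of the proof is the unfolding of a constant term, as in Langlands' theory and its versions for loop groups~\cite{k1,ga}. The local part applies the rank one reduction of Gindikin--Karpelevich and Casselman~\cite{ca} to a loop group, where it produces Cherednik's intertwiners. Double affine Hecke algebras were related to two-dimensional local fields in~\cite{k2,bkp}. The closest precedent for the one-branch computation (Theorem~\ref{local}) is due to A.~Mellit~\cite{me}, who obtained the modified Macdonald polynomials of type $A$ by counting nilpotent matrices over $k[[z]]$. For related counts attached to plane curve singularities see~\cite{c3,o}. Other $q$-series whose radial limits are quantum invariants of plumbed manifolds were introduced in~\cite{gppv}. Induction over the branches of the tree was used for them by Y.~Murakami~\cite{mu}.

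\section{Schubert cells and Macdonald polynomials}

\subsection{Notation}
Let $G$ be a split almost simple group over $\BZ$, of any isogeny type. We fix a Borel subgroup $B=HN$ with maximal torus $H$. We denote by $\fg,R,W,\theta,\rho,h^\vee$ the Lie algebra, the roots, the Weyl group, the highest root, the half-sum of positive roots and the dual Coxeter number. Let $Y$ be the lattice of cocharacters of $H$, and $Y_+$ the set of dominant ones. The invariant form on $Y$ is normalized by $(\theta^\vee,\theta^\vee)=2$, so that
\begin{equation}\label{killing}
\sum_{\alpha\in R}\la\alpha,\lambda\ra\la\alpha,\mu\ra=2h^\vee(\lambda,\mu).
\end{equation}
We use it to regard coweights as rational weights. For $\lambda\in Y_+$ let $\Pi_\lambda\supset B$ be the parabolic subgroup whose roots satisfy $\la\alpha,\lambda\ra\ge0$. Let $W_\lambda$ be the stabilizer of $\lambda$, and $W^\lambda$ the set of shortest representatives of $W/W_\lambda$.

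The field $k$ has $p$ elements, where $p$ is a prime power. We fix a real number $0<q<1$ and put
$$t=p^{-1},\quad v=qt^{h^\vee},\quad q_\alpha=q^{(\alpha^\vee,\alpha^\vee)/2},\quad h_\alpha=\la\rho,\alpha^\vee\ra .$$
All counting sums and integrals below have nonnegative terms, so they may be rearranged freely. An identity between convergent series for all $0<q<1$ is also an identity of their coefficients.

\subsection{Affine roots}
An affine root is a pair $a=(\alpha,j)\in R\times\BZ$. It is positive if $j>0$, or if $j=0$ and $\alpha>0$. The simple ones are $a_i=(\alpha_i,0)$ and $a_0=(-\theta,1)$. For $\lambda\in Y$ we put
$$a(\lambda)=\la\alpha,\lambda\ra+j,\qquad s_a\lambda=\lambda-a(\lambda)\alpha^\vee,\qquad\Delta_\lambda=\{a>0:\ a(\lambda)<0\}.$$
If $a$ is simple and $a(\lambda)>0$, then $\Delta_{s_a\lambda}=\{a\}\sqcup s_a\Delta_\lambda$. Every coweight is reached by such steps from one with $\Delta_\lambda=\emptyset$.

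Let $2\rho_\lambda$ be the sum of the positive roots with $\la\alpha,\lambda\ra>0$, and put $\rho(\lambda)=2\rho_\lambda-\rho$. Then $\rho(\lambda)$ is the half-sum of the roots which are positive on $\lambda-\epsilon\rho^\vee$, for small $\epsilon>0$. For dominant $\lambda$ it equals $w_\lambda\rho$, where $w_\lambda$ is the longest element of $W_\lambda$. By~\eqref{killing},
\begin{equation}\label{beta}
\beta_\lambda:=\sum_{(\alpha,j)\in\Delta_\lambda}\alpha=-h^\vee\lambda+2\rho_\lambda .
\end{equation}
We define
$$Q_a(\lambda)=q_\alpha^{a(\lambda)}\,t^{\la\rho(\lambda),\alpha^\vee\ra}.$$
Let $a=(\alpha,j)$ be simple and $a(\lambda)>0$. Then $\alpha$ is positive on $\lambda-\epsilon\rho^\vee$, so $Q_a(\lambda)<1$. From $\beta_{s_a\lambda}=\alpha+s_\alpha\beta_\lambda$ and $1-\la\rho,\alpha^\vee\ra=jh^\vee$ we get $\rho(s_a\lambda)=s_\alpha\rho(\lambda)$. Hence
\begin{equation}\label{equiv}
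Q_{s_ab}(s_a\lambda)=Q_b(\lambda)\quad\text{for every affine root }b.
\end{equation}

\subsection{Macdonald polynomials}\label{mac}
Let $X^\nu$, $\nu\in Y$, be the monomial basis of $\mathbb C[Y]$. The operators
\begin{equation}\label{DL}
T_i=t^{-1/2}s_i+\frac{t^{-1/2}-t^{1/2}}{X^{\alpha_i^\vee}-1}(s_i-1)\quad(i\ne0),\qquad T_0=T_{s_\theta}^{-1}X^{-\theta^\vee}
\end{equation}
act on it. Here $T_w$, $w\in W$, is the product of the $T_i$ along a reduced word. We write $T_a=T_i$ for $a=a_i$.

Let $E_\lambda$, $\lambda\in Y$, be the nonsymmetric Macdonald polynomials of the root system $R^\vee$ with parameters $q^{-1},t^{-1}$. We use the following standard facts, see~\cite[Chapter~3]{c1}, \cite[Chapter~5]{m2}, \cite{ry}.

a) Up to scalars, $E_\lambda=X^\lambda$ if $\Delta_\lambda=\emptyset$, and
\begin{equation}\label{inter}
E_{s_a\lambda}=\Big(t^{1/2}T_a+\frac{(1-t)Q_a(\lambda)}{1-Q_a(\lambda)}\Big)E_\lambda\qquad\text{if $a$ is simple and }a(\lambda)>0 .
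\end{equation}

b) For $\mu\in Y_+$, the sum $\sum_{w\in W}t^{-\ell(w)/2}T_wE_\mu$ is a multiple of the symmetric Macdonald polynomial $P_\mu$. The latter does not change under $(q,t)\mapsto(q^{-1},t^{-1})$.

c) The kernel
$$\Phi(\lambda,\mu)=P_\mu(q^{-\lambda}t^{-\rho})/P_\mu(t^{-\rho}),\qquad\lambda,\mu\in Y_+,$$
is symmetric. Here the value of $X^\nu$ at $q^{\lambda}t^{\gamma}$ is $q^{(\lambda,\nu)}t^{\la\gamma,\nu\ra}$.

We normalize $E_\lambda$ by $E_\lambda(t^\rho)=1$. For $\lambda,\mu\in Y_+$ and $w\in W$ we put
\begin{equation}\label{psi}
\Psi_w(\lambda,\mu)=t^{\ell(w)/2}\,(T_wE_\mu)(q^{-\lambda}t^{-\rho(\lambda)}).
\end{equation}

\subsection{Schubert cells}\label{cells}
Let $A$ be a complete regular local ring of dimension two with residue field $k$ and parameters $x,z$. Put $O=A/(x)$ and $K=O[1/z]$. Let $\Lambda$ be the completion of $A_{(x)}$; it is a discrete valuation ring with residue field $K$. The ring $\Lambda/(x^m)=(A/(x^m))[1/z]$ is locally compact, with compact open subring $A/(x^m)$. Thus a $\Lambda$-module of finite length $l$ is a locally compact group. Multiplication by $c\in\Lambda^\times$ scales its Haar measure by $|c|^l$, where $|c|$ is the absolute value of the residue of $c$ in $K$, and $|z|=t$.

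Put $\Gr=G(\Lambda[1/x])/G(\Lambda)$. Let $G_1\subset U\subset G(\Lambda)$ be the preimages of $1$ and of $N(K)$, and let $U^\circ=U\cap G(A)$. For $a=(\alpha,j)$ we write $u_a(c)=u_\alpha(cx^j)$. The group $u_a(\Lambda)$ fixes the point $x^{-\lambda}\in\Gr$ exactly when $a(\lambda)\ge0$.

The {\em Schubert cell} $C_\lambda$ is the orbit $Ux^{-\lambda}$. The group $U$ acts on it through a locally compact nilpotent quotient. So $C_\lambda$ has a unique $U$-invariant measure $dg$ for which the open subset $U^\circ x^{-\lambda}$ has volume $1$. Filtering $U$ and the stabilizer by root subgroups, we see that $\tau\in H(\Lambda)$ multiplies volumes by $|\beta_\lambda(\tau)|$. For dominant $\lambda$ the group $\Pi_\lambda(\Lambda)$ fixes $x^{-\lambda}$, and $C_\lambda=G_1x^{-\lambda}$.

\subsection{The defect}\label{defect}
For $g\in\Gr$ put $L_g=\Ad(g)(\fg\otimes\Lambda)$ and $L_g^\circ=L_g\cap(\fg\otimes A[1/x])$. Let $\mathsf P$ be a standard parahoric subgroup of $G(\Lambda[1/x])$, and let $L'=x^m\on{Lie}\mathsf P$ with $m\gg0$. We normalize the Haar measure on $L_g/L'$ so that the image of $L_g^\circ$ has volume $1$. For $h\in\mathsf P$ let $\|h,g\|$ be the factor by which
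$$\Ad(h):\ L_g/L'\to L_{hg}/L'$$
multiplies volumes. Clearly
\begin{equation}\label{cocycle}
\|hh',g\|=\|h,h'g\|\cdot\|h',g\|,\qquad\|h,g\|=1\ \text{ for }h\in\mathsf P\cap G(A[1/x]).
\end{equation}
An element $u\in U$ acts unipotently on every $u$-stable subquotient of finite length. Hence $\|u,g\|$ depends neither on $\mathsf P$ nor on $m$, and it equals $1$ if $ug=g$. So we may define the {\em defect} $\delta$ on $C_\lambda$ by
$$p^{\,2h^\vee\delta(ux^{-\lambda})}=\|u,x^{-\lambda}\|,\qquad u\in U .$$
By~\eqref{cocycle}, both $\delta$ and $dg$ are invariant under $U^\circ$ and $H(A)$. For dominant $\lambda$ they are also invariant under $\Pi_\lambda(A)$, since this group fixes $x^{-\lambda}$ and normalizes $G_1$ and $G_1\cap G(A)$. They are therefore invariant under every element of $G(A)$ which lies in $\Pi_\lambda$ modulo $x$.

\subsection{Reduction to the transversal curve}
On a regular two-dimensional scheme, a $G$-bundle defined away from finitely many closed points extends uniquely~\cite[Theorem~6.13]{cs}. Moreover, $G$-bundles on $\on{Spec}A$ are trivial. Hence $\Gr=G(A[1/x])/G(A)$. Put $O'=A/(z)$ and $K'=O'[1/x]$. Reduction modulo $z$ gives a $G(A[1/x])$-equivariant map
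$$\red:\ \Gr\to G(K')/G(O').$$
It is locally constant on each cell. Let $\bm_\lambda$ be the direct image under $\red$ of the measure $v^{\delta(g)}dg$ on $C_\lambda$, and let $I_\lambda$ be its total mass. The measure $\bm_\lambda$ is invariant under the Iwahori subgroup $\mathsf I\subset G(O')$.

For $\bar g\in N(K')x^{-\nu}G(O')$ put $\nu(\bar g)=\nu$. The Satake transform of a finitely supported measure $\bm$ on $G(K')/G(O')$ is
$$\CS(\bm)=\sum_{\bar g}\bm(\bar g)\,t^{-\la\rho,\nu(\bar g)\ra}X^{\nu(\bar g)}.$$
Its value at $t^\rho$ is the total mass of $\bm$.

\begin{thm}\label{local}
The measure $\bm_\lambda$ is finite and finitely supported, and $\CS(\bm_\lambda)=I_\lambda E_\lambda$. For dominant $\lambda$ we have
\begin{equation}\label{GK}
I_\lambda=\prod_{\alpha>0}\ \prod_{0<r<\la\alpha,\lambda\ra}\frac{1-q_\alpha^rt^{h_\alpha+1}}{1-q_\alpha^rt^{h_\alpha}} .
\end{equation}
\end{thm}

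\begin{proof}
{\em Step 1.} The Iwahori--Hecke algebra acts on finitely supported $\mathsf I$-invariant measures by
$$T_w\bm=t^{\ell(w)/2}\sum_{h\in\mathsf Iw\mathsf I/\mathsf I}h\,\bm .$$
This module is free of rank one over the Bernstein subalgebra, generated by the point mass at the base point~\cite{hkp}. For dominant $\nu$ the set $\mathsf Ix^\nu\mathsf I/\mathsf I$ has $p^{\la2\rho,\nu\ra}$ representatives, all in $N(O')x^\nu$. Hence $\CS(T_{x^\nu}\bm)=X^{-\nu}\CS(\bm)$, and $\CS$ is the usual isomorphism with the polynomial representation. Bernstein's relation gives the first formula in~\eqref{DL}. The second follows from $x^{\theta^\vee}=s_\theta s_{a_0}$, where the lengths add up.

If $\Delta_\lambda=\emptyset$, then $C_\lambda$ is a point and $\CS(\bm_\lambda)=t^{-\la\rho,\lambda\ra}X^\lambda$. We shall show that the $\bm_\lambda$ satisfy the recursion~\eqref{inter} exactly.

{\em Step 2.} Let $a=(\alpha,j)$ be simple with $a(\lambda)>0$. Let $\mathsf P$ be the minimal parahoric subgroup attached to $a$, and $U'\subset U$ its prounipotent radical. Thus $U=u_a(\Lambda)U'$ and $U/U'\cong K$. Let $\dot s\in\mathsf P\cap G(A[1/x])$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the homomorphism from $SL_2$ attached to $a$.

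The element $\dot s$ normalizes $U'$ and $U'\cap G(A)$, and takes $x^{-\lambda}$ to $x^{-s_a\lambda}$. The group $u_a(\Lambda)$ fixes $x^{-\lambda}$, while the stabilizer of $x^{-s_a\lambda}$ in $U$ lies in $U'$. So every point of $C_{s_a\lambda}$ is uniquely of the form
$$g=u_a(c)\,\dot s\,g_1,\qquad g_1\in C_\lambda,$$
where $c$ runs over a set of lifts to $\Lambda$ of the elements of $K$. Let $dc$ be the Haar measure on $K$ with $\on{vol}O=1$. The measure $dc\,dg_1$ is $U$-invariant and gives volume $1$ to $U^\circ x^{-s_a\lambda}$. Hence it equals $dg$. Writing $g_1=ux^{-\lambda}$ with $u\in U'$, we get from~\eqref{cocycle}
\begin{equation}\label{dg}
p^{\,2h^\vee\delta(g)}=\|u_a(c)\dot su,\,x^{-\lambda}\| .
\end{equation}

{\em Step 3.} If $|c|\le1$, we choose $c\in A$. Then $\delta(g)=\delta(g_1)$ and $\red(g)=u_a(c)\dot s\red(g_1)$. The measure $u_a(c)\dot s\,\bm_\lambda$ depends only on the image of $c$ in $k$. This region therefore contributes $t\sum_{c\in k}u_a(c)\dot s\,\bm_\lambda=t^{1/2}T_a\bm_\lambda$.

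If $|c|=p^r$ with $r>0$, we choose $c\in z^{-r}A^\times$ and use the identity
$$u_a(c)\dot s=u_{-a}(c^{-1})\,\tau\,u_a(-c^{-1}),\qquad\tau=\alpha^\vee(c).$$
Put $g_2=\tau u_a(-c^{-1})g_1\in C_\lambda$. Then $dg_2=p^{r\la\beta_\lambda,\alpha^\vee\ra}dg_1$. The element $u_{-a}(c^{-1})$ lies in $\mathsf P\cap G(A[1/x])$ and is trivial modulo $z$. Hence $\red(g)=\red(g_2)$, and~\eqref{dg} equals $p^{2h^\vee\delta(g_2)}\|\tau,x^{-\lambda}\|$.

For a root $\gamma$, the $\gamma$-weight part of $L_{x^{-\lambda}}/L'$ has length $\la\gamma,\lambda\ra+m$, increased by $1$ if $\gamma<0$ and decreased by $1$ if $\gamma=-\alpha$. So $\|\tau,x^{-\lambda}\|$ is $|c|$ raised to the power
$$2h^\vee(\lambda,\alpha^\vee)+\la\alpha-2\rho,\alpha^\vee\ra=2h^\vee n,\qquad n:=(\lambda,\alpha^\vee)+j=a(\lambda)\tfrac{(\alpha^\vee,\alpha^\vee)}2 .$$
Thus $\delta(g)=\delta(g_2)+rn$. The set $|c|=p^r$ has volume $(1-t)p^r$, so it contributes
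$$(1-t)\big(v^np^{1-\la\beta_\lambda,\alpha^\vee\ra}\big)^r\,\bm_\lambda=(1-t)Q_a(\lambda)^r\,\bm_\lambda .$$
Here we used $1-\la\beta_\lambda,\alpha^\vee\ra=h^\vee n-\la\rho(\lambda),\alpha^\vee\ra$, which follows from~\eqref{beta}. Summing over $r$ proves the recursion, and with it the first assertions.

{\em Step 4.} The operator $t^{1/2}T_a$ preserves total mass. Hence $I_{s_a\lambda}/I_\lambda=(1-tQ_a(\lambda))/(1-Q_a(\lambda))$. By~\eqref{equiv} and induction,
$$I_\lambda=\prod_{b\in\Delta_\lambda}\frac{1-tQ_b(\lambda)^{-1}}{1-Q_b(\lambda)^{-1}} .$$
For dominant $\lambda$ the set $\Delta_\lambda$ consists of the $b=(-\alpha,j)$ with $0<j<\la\alpha,\lambda\ra$. For these $Q_b(\lambda)^{-1}=q_\alpha^{\la\alpha,\lambda\ra-j}t^{\la w_\lambda\rho,\alpha^\vee\ra}$. Replacing $\alpha$ by $w_\lambda\alpha$ gives~\eqref{GK}.
\end{proof}

\subsection{Two branches}\label{two}
Let $\lambda,\mu\in Y_+$ and $w\in W$, with a lift $\dot w\in G(\BZ)$. Let $C'_\mu$ be the cell defined with $x$ and $z$ interchanged. We transport $\delta$ and the measure from $C'_\mu$ to $\dot wC'_\mu$.

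A point $g'\in\dot wC'_\mu$ has a representative $\gamma\in G(A[1/z])$. By the Iwasawa decomposition we may choose it so that its reduction modulo $x$ lies in $N(K)z^{-\nu}$, where $\nu=\nu(\red g')$. Then $\gamma\in Uz^{-\nu}$, so $\gamma$ preserves $C_\lambda$. The representative is unique up to $U^\circ$ on the right.

\begin{prop}\label{node}
a) We have
$$\int_{\dot wC'_\mu}\int_{C_\lambda}v^{\,\delta(g')-(\lambda,\nu)+\delta(\gamma^{-1}g)}\,dg\,dg'=I_\lambda I_\mu\Psi_w(\lambda,\mu).$$

b) The number $\Psi_w(\lambda,\mu)$ depends only on the double coset $W_\lambda wW_\mu$, and
$$\sum_{w\in W}p^{\ell(w)}\Psi_w(\lambda,\mu)=\Phi(\lambda,\mu)\sum_{w\in W}p^{\ell(w)} .$$
\end{prop}

\begin{proof}
a) The substitution $g\mapsto\gamma^{-1}g$ shows that $\int v^{\delta(\gamma^{-1}g)}dg=t^{-\la\beta_\lambda,\nu\ra}I_\lambda$. By~\eqref{beta},
\begin{equation}\label{char}
v^{-(\lambda,\nu)}t^{-\la\beta_\lambda,\nu\ra}=q^{-(\lambda,\nu)}t^{-\la2\rho_\lambda,\nu\ra}=t^{-\la\rho,\nu\ra}X^\nu(q^{-\lambda}t^{-\rho(\lambda)}).
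\end{equation}
So the double integral is $I_\lambda$ times the value of $\CS(\dot w\bm_\mu)$ at $q^{-\lambda}t^{-\rho(\lambda)}$. The transform $\CS$ is invariant under translations by $N$. Hence
$$\CS(\dot w\bm_\mu)=t^{\ell(w)/2}T_w\CS(\bm_\mu)=I_\mu\,t^{\ell(w)/2}T_wE_\mu$$
by Theorem~\ref{local}, applied to the second branch.

b) The measure $\bm_\mu$ is invariant under lifts of $W_\mu$ by~\ref{defect}. Since $\lambda$ and $2\rho_\lambda$ are rational characters of $\Pi_\lambda$, the function~\eqref{char} of $\red g'$ is invariant under $\Pi_\lambda(O)$. This proves the first claim. Each polynomial $t^{\ell(w)/2}T_wE_\mu$ is the transform of a probability measure, so it takes the value $1$ at $t^\rho$. By~\ref{mac}\,b), the average of these polynomials with weights $p^{\ell(w)}$ is $P_\mu/P_\mu(t^\rho)$. Finally, $q^{-\lambda}t^{-\rho(\lambda)}$ is $W$-conjugate to $q^{-\lambda}t^{-\rho}$, and $t^\rho$ to $t^{-\rho}$.
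\end{proof}

\section{Modifications and the mass formula}

\subsection{Modifications}\label{setup}
Let $S$ be a regular two-dimensional scheme, proper over a complete noetherian local ring with residue field $k$. We assume that the reduced closed fibre $D=\bigcup_{i\in V}D_i$ is a divisor with simple normal crossings, that the curves $D_i$ are geometrically connected, and that the nodes are rational over $k$. Resolutions of singularities and regular models of curves are the main examples. Let $g_i$ be the genus of $D_i$, let $\zeta_i(u)=\prod_{y\in D_i}(1-u^{\deg y})^{-1}$ be its zeta function, and put $e_i=-D_i\cdot D_i$.

A modification of a $G$-bundle $\CF$ on $S$ is an isomorphism class of $G$-bundles $\CE$ on $S$ identified with $\CF$ over $S\setminus D$. Its {\em instanton number} is
$$n(\CE,\CF)=\frac1{2h^\vee}\big(\chi(\ad\CF/\mathcal N)-\chi(\ad\CE/\mathcal N)\big).$$
Here $\mathcal N$ is any common coherent subsheaf which agrees with both off $D$, and $\chi$ is computed by lengths. This number is additive under composition of modifications. For bundles coming from a smooth projective surface it equals $c_2(\CE)-c_2(\CF)$, by Riemann--Roch.

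Let $\Lambda_i$ be the completed local ring of $S$ at the generic point of $D_i$, with uniformizer $x$. A $G$-bundle on $D_i$ is generically trivial, by $\on{Br}(D_i)=0$ and~\cite{h2}. So $\CF$ and $\CE$ are trivial over $\Lambda_i$. By gluing and~\cite[Theorem~6.13]{cs}, a modification of $\CF$ is the same as an arbitrary collection of points of the sets $G(\Lambda_i[1/x])/G(\Lambda_i)$, $i\in V$.

The $i$-th point has the form $hx^{-\lambda_i}$, with $h\in G(\Lambda_i)$ and a unique $\lambda_i\in Y_+$. The class of $h$ in $(G/\Pi_{\lambda_i})(k(D_i))$ is well defined. It gives a reduction $\sigma_i$ of $\CF|_{D_i}$ to $\Pi_{\lambda_i}$. We call $(\lambda_i,\sigma_i)$ the {\em type} of $\CE$ along $D_i$. The {\em degree} $\deg\sigma_i$ is the functional taking a character of $\Pi_{\lambda_i}$ to the degree of the associated line bundle. For $\bl=(\lambda_i)\in Y_+^V$ we put
$$Z_\bl(\CF)=\sum_{\CE\text{ with coweights }\bl}v^{\,n(\CE,\CF)},\qquad Z(\CF)=\sum_\bl Z_\bl(\CF).$$

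\subsection{The genus}
Let $\CF_0$ be a $G$-bundle on $D$. Its genus $\Gen(\CF_0)$ is the set of isomorphism classes of $G$-bundles on $S$ identified with $\CF_0$ over $D$. It is the inverse limit of the finite sets $\Gen_m$ defined in the same way for the thickenings $mD$. We give each class in $\Gen_m$ a weight proportional to $1/|\on{Aut}|$, where automorphisms are required to be trivial on $D$. We shall see in~\ref{adeles} that these weights define a probability measure $d\CF$ on $\Gen(\CF_0)$.

For $\lambda\in Y_+$ and a degree $d$ we put $f(\lambda)=q^{(\lambda,\lambda)/2}t^{\la\rho,\lambda\ra}$ and
$$\omega_i(\lambda,d)=f(\lambda)^{e_i}\,q^{-(\lambda,d)}\,t^{-\la2\rho_\lambda,d\ra}\prod_{\alpha>0}\ \prod_{0<r<\la\alpha,\lambda\ra}t^{g_i-1}\frac{\zeta_i(q_\alpha^rt^{h_\alpha})}{\zeta_i(q_\alpha^rt^{h_\alpha+1})} .$$
We choose any total order on $V$. Given reductions $\sigma_i,\sigma_j$ and a node $y\in D_i\cap D_j$ with $i>j$, let $w_y\in W$ represent their relative position at $y$. This means that in some frame of $\CF_0$ at $y$ we have $\sigma_i(y)=\Pi_{\lambda_i}$ and $\sigma_j(y)=\dot w_y\Pi_{\lambda_j}$.

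\begin{thm}\label{main}
For every $G$-bundle $\CF_0$ on $D$ and every $\bl\in Y_+^V$,
$$\int_{\Gen(\CF_0)}Z_\bl(\CF)\,d\CF=\sum_{(\sigma_i)}\ \prod_{i\in V}\omega_i(\lambda_i,\deg\sigma_i)\prod_{i>j}\ \prod_{y\in D_i\cap D_j}\Psi_{w_y}(\lambda_i,\lambda_j),$$
where $\sigma_i$ runs over the reductions of $\CF_0|_{D_i}$ to $\Pi_{\lambda_i}$. Both sides are finite.
\end{thm}

The proof is given in~\ref{proof}, after two preliminary steps.

\subsection{Adeles}\label{adeles}
Deformations of bundles on a curve are unobstructed, and formal bundles on $S$ are algebraic. So we may fix $\CF^\circ\in\Gen(\CF_0)$. Let $\CU$ be the sheaf of its automorphisms which are trivial on $D$, and $\CU_m$ the corresponding sheaf on $mD$. The latter is an iterated central extension of the vector bundles $\ad\CF_0(-jD)$, $0<j<m$.

For a closed point $y\in D_i$ let $A_y$ be the completed local ring of $S$. Let $\Lambda_{i,y}$ be the ring $\Lambda$ of~\ref{cells} attached to $A_y$ and the branch $D_i$. Let $\BA_i\subset\prod_y\Lambda_{i,y}$ be the inverse limit of the adele rings of the curves $mD_i$.

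For $u\in\prod_i\CU(\BA_i)$ we get a bundle $\CF_u\in\Gen(\CF_0)$ by regluing the restrictions of $\CF^\circ$ to the $\Lambda_i$ and the $A_y$ by means of $u$. Torsors under $\CU_m$ are trivial on affine schemes, so
$$\Gen_m=\prod_y\CU_m(A_y)\Big\backslash\prod_i\CU_m(\BA_i)\Big/\prod_i\CU_m(\Lambda_i),$$
and the stabilizers are the automorphism groups. The subgroup $\CU_m(\Lambda_i)$ is discrete and cocompact in $\CU_m(\BA_i)$. Hence our weights on $\Gen_m$ are the image of the invariant probability measure $du$ on $\prod_i\CU_m(\BA_i)/\CU_m(\Lambda_i)$. In particular they are compatible for different $m$. For fixed $\bl$ a deep congruence subgroup acts trivially on the cells, so the integrals below can be taken at a finite level $m$.

Fix $i$ and a type $(\lambda,\sigma)$ along $D_i$. For each $y\in D_i$ choose a frame over $A_y$ in which $\sigma$ is the standard reduction. A modification of this type then gives points $g_y\in C_\lambda(\Lambda_{i,y})$. By~\ref{defect}, the defect $\delta(g_y)$ and the measure $dg_y$ do not depend on the frame. They are computed for the residue field of $y$.

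Let $\mathcal C$ be the set of modifications of $\CF^\circ|_{\Lambda_i}$ of type $(\lambda,\sigma)$. It is a single $\CU(\Lambda_i)$-orbit. An element $c\in\mathcal C$, regarded as a modification of $\CF_u$, has local components $g_y=u_yc$.

\begin{lem}\label{curve}
Put $d=\deg\sigma$.

a) Let $\CF$ be any $G$-bundle on $S$, and let $\CE$ be a modification of $\CF$ along $D_i$ alone, of type $(\lambda,\sigma)$. Then
$$n(\CE,\CF)=\tfrac12e_i(\lambda,\lambda)-(\lambda,d)+\sum_{y\in D_i}\deg(y)\,\delta(g_y).$$

b) For a measurable function $\phi\ge0$ on the restricted product of the $C_\lambda(\Lambda_{i,y})$,
$$\int_{\CU(\BA_i)/\CU(\Lambda_i)}\ \sum_{c\in\mathcal C}\phi(uc)\,du=p^{\,\chi}\int\phi\,\prod_ydg_y,$$
where $\chi=(1-g_i)|\Delta_\lambda|+\la\beta_\lambda,d\ra+e_i\big(\tfrac12h^\vee(\lambda,\lambda)-\la\rho,\lambda\ra\big)$.
\end{lem}

\begin{proof}
Both statements concern only the formal neighbourhood of $D_i$. Lift $\sigma$ to a $\Pi_\lambda$-bundle on this neighbourhood, and let $\CF'$ be the induced $G$-bundle. Since $\Pi_\lambda$ fixes $x^{-\lambda}$, this point defines a modification $\CE'$ of $\CF'$ of type $(\lambda,\sigma)$, with all defects zero. The weights of $\lambda$ define a filtration $\fg_{\ge l}$ of $\ad\CF'$ with graded pieces $\fg_l$.

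a) The induced filtration of $\ad\CE'$ has graded pieces $\fg_l(lD_i)$. If $\fg_l$ has rank $r_l$, the relative Euler characteristic of $\fg_l(lD_i)$ and $\fg_l$ is
$$l\big(\deg\fg_l|_{D_i}+r_l(1-g_i)\big)-\tfrac12r_le_i\,l(l+1).$$
We sum over $l$, using $r_l=r_{-l}$ and~\eqref{killing}. This gives $n(\CE',\CF')=\frac12e_i(\lambda,\lambda)-(\lambda,d)$.

The bundles $\CF$ and $\CF'$ agree on $D_i$, and the congruence subgroup is transitive on generic modifications of a given type. So the pair $(\CF,\CE)$ is obtained from $(\CF',\CE')$ by regluing with an adele $u$ of the congruence subgroup, and $g_y=u_yx^{-\lambda}$.

Consider the sheaves $\ad\CF/\ad\CF(-mD_i)$ and $\ad\CE/\ad\CF(-mD_i)$ for $m\gg0$. They have no embedded points, and their generic stalks do not depend on $u$. For such a sheaf $\mathcal M$ with fixed generic stalk, the adelic description of cohomology shows that $p^{\chi(\mathcal M)}$ is proportional to the volume of $\prod_y\widehat{\mathcal M}_y$. For the first sheaf this volume does not depend on $u$, since $u$ is unipotent. For the second, $\widehat{\mathcal M}_y$ is the image of $\Ad(u_y)^{-1}L^\circ_{g_y}$. Its volume is $\|u_y,x^{-\lambda}\|^{-1}=p^{-2h^\vee\deg(y)\delta(g_y)}$. This proves a).

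b) Both sides are unchanged when $\CF^\circ$ is reglued, so we may take $\CF^\circ=\CF'$. We may also replace $\CU$ by the congruence sheaf of $D_i$, which has the same points over $\Lambda_i$ and $\BA_i$. Let $\CU'\subset\CU$ be the stabilizer of $\CE'$. The congruence filtrations of $\CU$ and $\CU'$ have graded pieces $\ad\CF'(-jD_i)$ and $\fg_{\ge-j}(-jD_i)$ on $D_i$, for $j\ge1$.

The integral unfolds to the integral of $\phi$ over $\CU(\BA_i)/\CU'(\BA_i)$, where both groups carry the Haar measures of covolume $1$. For a vector bundle on $D_i$, the measure of covolume $1$ gives the integral adeles the volume $p^{h^0-h^1}$. These volumes multiply in central extensions. So the quotient measure is $p^\chi\prod dg_y$, with
$$\chi=\sum_{0<j<l}\chi\big(D_i,\fg_{-l}(-jD_i)\big)=\sum_{\alpha>0}\ \sum_{0<j<\la\alpha,\lambda\ra}\big(1-g_i-\la\alpha,d\ra+je_i\big).$$
By~\eqref{killing} and~\eqref{beta} this is the stated number.
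\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{proof}
Fix the reductions $\sigma_i$, of degrees $d_i$. Let $\CE$ be a modification of $\CF$ with types $(\lambda_i,\sigma_i)$. Let $\CE_{\le i}$ (resp.\ $\CE_{<i}$) be the bundle obtained from $\CF$ by modifying only along the $D_j$ with $j\le i$ (resp.\ $j<i$). Then
$$n(\CE,\CF)=\sum_in(\CE_{\le i},\CE_{<i}).$$
We compute each term by Lemma~\ref{curve}\,a). Along $D_i$, the bundle $\CE_{<i}$ differs from $\CF$ only at the nodes $y\in D_i\cap D_j$ with $j<i$.

At such a node, choose a frame of $\CF$ on $D_i$ in which $\sigma_i$ is standard, and a frame on $D_j$ in which $\sigma_j$ is the $\dot w_y$-translate of the standard reduction. They can be chosen to agree at $y$, and then they lift to a frame over $A_y$. Now $\CE$ is given at $y$ by a pair $(g,g')\in C_{\lambda_i}\times\dot w_yC'_{\lambda_j}$, as in~\ref{two}.

The element $\gamma$ of~\ref{two} is a frame of $\CE_{<i}$ at $y$. Since $\gamma$ lies in $N(K)z^{-\nu}$ modulo $x$, the reduction $\sigma_i$ extends to $\CE_{<i}|_{D_i}$ as the standard reduction in this frame. Its degree increases by $\nu$, and the point $g$ becomes $\gamma^{-1}g$. Therefore
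\begin{multline*}
n(\CE,\CF)=\sum_i\Big(\tfrac12e_i(\lambda_i,\lambda_i)-(\lambda_i,d_i)\Big)+\sum_{y\text{ smooth}}\deg(y)\,\delta(g_y)\\
+\sum_{y\text{ node}}\big(\delta(g')-(\lambda_i,\nu)+\delta(\gamma^{-1}g)\big).
\end{multline*}

We take $\CF=\CF_u$, sum $v^{n(\CE,\CF)}$ over $\CE$, and integrate over $u$. Applying Lemma~\ref{curve}\,b) for each $i$, we obtain a product of local integrals. A node gives $I_{\lambda_i}I_{\lambda_j}\Psi_{w_y}(\lambda_i,\lambda_j)$ by Proposition~\ref{node}. A smooth point $y\in D_i$ gives $I_{\lambda_i}$ with $q,t$ replaced by $q^{\deg y},t^{\deg y}$. By~\eqref{GK}, the product of the factors $I_{\lambda_i}$ over all points of $D_i$ is the ratio of zeta values in $\omega_i$. The Euler products converge because $q_\alpha^rt^{h_\alpha}<t$. The remaining factor attached to $D_i$ is
$$v^{\frac12e_i(\lambda_i,\lambda_i)-(\lambda_i,d_i)}p^{\,\chi}=f(\lambda_i)^{e_i}\,q^{-(\lambda_i,d_i)}\,t^{-\la2\rho_{\lambda_i},d_i\ra}\,t^{(g_i-1)|\Delta_{\lambda_i}|}.$$
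Summing over the $\sigma_i$ gives the formula.

Finally, $\Psi_w(\lambda_i,\lambda_j)$ takes finitely many values. The series $\sum_\sigma q^{-(\lambda,\deg\sigma)}t^{-\la2\rho_\lambda,\deg\sigma\ra}$ is an Eisenstein series of $\Pi_\lambda$ on $D_i$. For $q<1$ it lies in Godement's range of convergence. So both sides are finite. \qed

\begin{cor}
If $H^1(D,\ad\CF_0(-jD))=0$ for all $j\ge1$, then the right hand side in Theorem~\ref{main} equals $Z_\bl(\CF)$ for every $\CF$ with $\CF|_D\cong\CF_0$.
\end{cor}

\begin{proof}
All $\CU_m$-torsors are trivial, so the genus has one class.
\end{proof}

\section{Surface singularities}

\subsection{The state sum}\label{state}
Let $\Gamma$ be a tree with vertex set $V$ and weights $e_i$. We assume that its intersection matrix, with $-e_i$ on the diagonal and $1$ for each edge, is negative definite. Plumbing circle bundles over spheres along $\Gamma$ gives an oriented rational homology sphere $M_\Gamma$. It is the link of any complex singularity with this resolution graph.

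For $\lambda\in Y_+$ write $m_\alpha=\la\alpha,\lambda\ra$. With $(u;q)_m=\prod_{r=0}^{m-1}(1-uq^r)$, put
$$\Omega(\lambda)=\prod_{\alpha>0}t^{-m_\alpha}\,\frac{1-q_\alpha^{m_\alpha}t^{h_\alpha}}{1-t^{h_\alpha}}\cdot\frac{(t^{h_\alpha+1};q_\alpha)_{m_\alpha}}{(q_\alpha t^{h_\alpha-1};q_\alpha)_{m_\alpha}},$$
and define
\begin{equation}\label{ZG}
Z_\Gamma(q,t)=\sum_{\bl\in Y_+^V}\ \prod_{i\in V}\Omega(\lambda_i)f(\lambda_i)^{e_i}\prod_{\text{edges }ij}\Phi(\lambda_i,\lambda_j).
\end{equation}

By the proof of Proposition~\ref{node}\,b), the polynomial $P_\mu/P_\mu(t^\rho)$ is the transform of a probability measure. Its exponents lie in the convex hull of $W\mu$. So the term of~\eqref{ZG} is at most $C^{1+\sum|\lambda_i|}$ times $q$ raised to the power
$$\tfrac12\sum_ie_i|\lambda_i|^2-\sum_{\text{edges }ij}|\lambda_i||\lambda_j| .$$
This is a positive definite form in the $|\lambda_i|$. It also bounds the order of the term in $q$ from below. Hence~\eqref{ZG} converges, both numerically and as a formal series in a root of $q$.

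\begin{thm}\label{tree}
Let $S$ be as in~\ref{setup}, with all $D_i$ rational and with dual graph $\Gamma$. Let $\CF_0$ be the trivial bundle on $D$. Then
$$\int_{\Gen(\CF_0)}Z(\CF)\,d\CF=Z_\Gamma(q,t),$$
and the identity holds for each $\bl$ separately. The coefficients of $Z_\Gamma$, as a series in $q$, lie in $\BZ[t^{\pm1/2}]$.
\end{thm}

\begin{proof}
Choose a root of $\Gamma$, and order $V$ so that each vertex precedes its parent. A reduction $\sigma_i$ is now a map $\BP^1\to G/\Pi_{\lambda_i}$. The group $G(k)^V$ acts on collections $(\sigma_i)$ and preserves the degrees. So in Theorem~\ref{main} we may average the product over the nodes with respect to this group.

Let $j$ be a leaf with parent $i$, and $y=D_i\cap D_j$. Averaging over the $j$-th copy of $G(k)$ makes $\sigma_j(y)$ uniformly distributed. By the Bruhat decomposition and Proposition~\ref{node}\,b), the factor at $y$ becomes $\Phi(\lambda_i,\lambda_j)$. This no longer depends on $\sigma_i$. We remove the leaf and continue. It remains to show that
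\begin{equation}\label{vertex}
\sum_{\sigma:\ \BP^1\to G/\Pi_\lambda}\omega_i(\lambda,\deg\sigma)=\Omega(\lambda)f(\lambda)^{e_i}.
\end{equation}

For $\BP^1$ we have $t^{-1}\zeta(u)/\zeta(tu)=(1-tu)/(t-u)$. The Eisenstein series of the trivial bundle on $\BP^1$ equals its constant term along $N$, because all $N$-bundles on $\BP^1$ are trivial. Langlands' formula for the constant term (see~\cite{h1}, and~\cite{fmt} for its use on $G/\Pi_\lambda$) therefore reads
$$\sum_\sigma q^{-(\lambda,\deg\sigma)}t^{-\la2\rho_\lambda,\deg\sigma\ra}=\sum_{w\in W^\lambda}\ \prod_{\alpha>0,\ w\alpha<0}\frac{1-t\eta_\alpha}{t-\eta_\alpha},\qquad\eta_\alpha=q_\alpha^{m_\alpha}t^{\la w_\lambda\rho,\alpha^\vee\ra}.$$
For a simple root with $m_\alpha=0$ we have $\eta_\alpha=t^{-1}$, so the sum may be extended to all of $W$. By Macdonald's identity~\cite{m1} it equals
$$\sum_{w\in W}p^{\ell(w)}\cdot\prod_{\alpha>0}\frac{1-\eta_\alpha}{1-\eta_\alpha/t}=|(G/\Pi_\lambda)(k)|\prod_{m_\alpha>0}\frac{1-q_\alpha^{m_\alpha}t^{h_\alpha}}{1-q_\alpha^{m_\alpha}t^{h_\alpha-1}} .$$
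Here $|(G/\Pi_\lambda)(k)|=\prod_{m_\alpha>0}t^{-1}(1-t^{h_\alpha+1})/(1-t^{h_\alpha})$. Multiplying by the zeta factors of $\omega_i$ gives~\eqref{vertex}.

For the last assertion, the recursion for $\bm_\mu$ and~\eqref{GK} show that each $\Psi_w$ has coefficients in $\BZ[t^{\pm1/2}]$. The same then holds for
$$|(G/\Pi_\mu)(k)|\,\Phi(\lambda,\mu)=\sum_{w\in W^\mu}p^{\ell(w)}\Psi_w(\lambda,\mu).$$
It also holds for $\Omega(\mu)/|(G/\Pi_\mu)(k)|$. It remains to pair each edge with its end farther from the root.
\end{proof}

\begin{thm}\label{rational}
Let $S$, as in~\ref{setup}, be a resolution of a complete rational surface singularity, with dual graph $\Gamma$. Then
$$\sum_\CE v^{\,n(\CE)}=Z_\Gamma\big(v\,|k|^{h^\vee},\,|k|^{-1}\big),$$
where $\CE$ runs over the $G$-bundles on $S$ trivialized on $S\setminus D$, and $n(\CE)$ is the instanton number relative to the trivial bundle.
\end{thm}

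\begin{proof}
Rationality means $H^1(S,\CO)=0$. So $H^1(\CO_C)=0$ for every effective cycle $C$ supported on $D$. In particular $D$ is a tree of rational curves. By Theorem~\ref{tree} it suffices to show that a trivialization of a $G$-bundle on $D$ extends to $S$.

The obstruction to extending it from a cycle $C\ge D$ to $C+D_i$ lies in $\fg\otimes H^1(D_i,\CO(-C))$. This group vanishes if $C\cdot D_i\le1$. We construct a cofinal sequence of such steps, following Laufer~\cite{l}.

We first go from $0$ to $D$, adding components so that the cycle stays connected. Each step has $C\cdot D_i\le1$, and $H^0(\CO_D)=k$. Suppose now that $H^0(\CO_C)=k$ and $C\cdot D_i>0$ for some $i$. Consider the sequence
$$0\to\CO_{D_i}(-C)\to\CO_{C+D_i}\to\CO_C\to0 .$$
The first sheaf has no sections, and $H^0(\CO_{C+D_i})\to k$ is onto. Hence $H^0(\CO_{C+D_i})=k$ and $H^1(\CO_{D_i}(-C))=0$, so $C\cdot D_i=1$. We replace $C$ by $C+D_i$.

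By negative definiteness this process stops at a cycle $C_0$ with $C_0\cdot D_i\le0$ for all $i$. We can then repeat the same steps starting from $C_0,2C_0,\dots$. So the trivialization extends to the formal completion, and hence to $S$.
\end{proof}

\subsection{Blowing up}
Let $Z_\bullet=\sum_\lambda\Omega(\lambda)f(\lambda)$ be the series of a single vertex with $e=1$. By Theorem~\ref{rational} it counts bundles on the blowup of a regular point. It is thus a form of Kapranov's blowup function~\cite{k1}. For $G=SL_2$ it begins with $1+(p^3+p^2)v$.

\begin{thm}\label{invariance}
The series $Z_\Gamma/Z_\bullet^{|V|}$ depends only on $G$ and the oriented manifold $M_\Gamma$.
\end{thm}

\begin{proof}
By Neumann's theorem~\cite{n}, negative definite trees with the same oriented boundary are related by blowing up and down. So it suffices to prove
\begin{equation}\label{cmm}
f(\lambda)f(\mu)\sum_{\nu\in Y_+}\Omega(\nu)f(\nu)\,\Phi(\lambda,\nu)\Phi(\nu,\mu)=Z_\bullet\cdot\Phi(\lambda,\mu).
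\end{equation}
Indeed, this describes the blowup of an edge, and its case $\mu=0$ describes the addition of a leaf.

Let $S$ be the minimal resolution of the singularity $A_2$ over $k$, and let $\pi:\widetilde S\to S$ be the blowup of the node. A modification $\widetilde\CE$ of the trivial bundle on $\widetilde S$ determines a modification $\CE$ on $S$, by extension across the node. Then $\widetilde\CE$ is an arbitrary modification of $\pi^*\CE$ along the exceptional curve of $\pi$. The bundle $\pi^*\CE$ is trivial on the formal neighbourhood of this curve. It has the same instanton number as $\CE$, because $R\pi_*\CO=\CO$.

So if we fix the coweights $\lambda,\mu$ on the two old components, the count on $\widetilde S$ is $Z_\bullet$ times the count on $S$. By Theorems~\ref{tree} and~\ref{rational} this is~\eqref{cmm} for $t=1/|k|$. The coefficients of both sides are rational functions of $t$, so the identity holds for all $t$.
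\end{proof}

\begin{rem}
{\em Formula~\eqref{cmm} is the Jackson integral form of Cherednik's difference Macdonald--Mehta identity~\cite{c2}. The proof above shows that it expresses the blowup of the intersection point of two curves.}
\end{rem}

\section{Witten--Reshetikhin--Turaev invariants}

\subsection{The specialization $t=q$}
In this section $G$ is adjoint and simply laced, of rank $r$. Then $Y$ is the weight lattice of the dual group; let $Y_0\subset Y$ be its root lattice. For $x,x'\in Y$ put
$$\sa(x,x')=\sum_{w\in W}(-1)^{\ell(w)}q^{-(wx,x')},\qquad\sa(x)=\sa(\rho,x).$$
At $t=q$ the polynomial $P_\lambda$ is the Weyl character, and $\Omega(\lambda)=(\sa(\lambda+\rho)/\sa(\rho))^2$. Setting $x_i=\lambda_i+\rho$ in~\eqref{ZG} we get
\begin{equation}\label{zG}
z_\Gamma(q):=Z_\Gamma(q,q)=\sum_{(x_i)}\ \prod_i\Big(\frac{\sa(x_i)}{\sa(\rho)}\Big)^{2-\on{val}(i)}q^{\frac{e_i}2(|x_i|^2-|\rho|^2)}\prod_{\text{edges }ij}\frac{\sa(x_i,x_j)}{\sa(\rho)},
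\end{equation}
where $\on{val}(i)$ is the valency of $i$. This is a Laurent series in a root of $q$, convergent for $0<|q|<1$.

By Theorem~\ref{tree}, $z_\Gamma(1/|k|)$ is the average over the trivial genus of the mass
$$\sum_\CE|k|^{-(h^\vee+1)\,n(\CE,\CF)} .$$
These masses, taken over all finite extensions of $k$, determine the series $z_\Gamma$.

Let $\kappa>h^\vee$ be an integer. Let $z^\kappa_\Gamma$ be the finite sum obtained from~\eqref{zG} by imposing $\la\theta,x_i\ra<\kappa$ and putting $q=\exp(-2\pi\sqrt{-1}/\kappa)$. The Gauss sum $z^\kappa_\bullet$ is nonzero. By the surgery formula~\cite{rt,bk},
$$\tau_\kappa(M_\Gamma)=z_\Gamma^\kappa/(z^\kappa_\bullet)^{|V|}$$
is the Witten--Reshetikhin--Turaev invariant of $M_\Gamma$ for the simply connected dual group at level $\kappa-h^\vee$, normalized by $\tau_\kappa(S^3)=1$.

\begin{thm}\label{wrt}
Put $q=\exp(-\varepsilon-2\pi\sqrt{-1}/\kappa)$, with fractional powers defined by this exponent. Then
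$$\lim_{\varepsilon\to0+}\frac{z_\Gamma(q)}{z_\bullet(q)^{|V|}}=|H_1(M_\Gamma,\BZ)|^{-r/2}\,\tau_\kappa(M_\Gamma).$$
\end{thm}

\begin{proof}
{\em Step 1.} Choose a root $o$ of $\Gamma$. Starting from the leaves, define $W$-anti-invariant functions of a regular $x\in Y$ by
\begin{equation}\label{branch}
R_j(x)=\sa(x)\prod_{l\text{ child of }j}\frac{F_l(x)}{\sa(x)},\qquad F_j(x)=\sum_{x'\in Y\text{ regular}}\sa(x,x')\,q^{e_j|x'|^2/2}R_j(x').
\end{equation}
Then $z_\Gamma(q)$ is $|W|^{-|V|}F_o(\rho)$ times a product of powers of $q$ and $\sa(\rho)$. This product has a nonzero limit.

Write $\bar x$ for the class of $x$ in $Y/\kappa Y_0$. Call it regular if no $\la\alpha,x\ra$ is divisible by $\kappa$. Define $\bar R_j,\bar F_j$ by~\eqref{branch} at $\varepsilon=0$, with the sum taken over regular classes. The group $W\ltimes\kappa Y_0$ acts simply transitively on alcoves. So $z_\Gamma^\kappa$ is expressed through $\bar F_o(\bar\rho)$ in the same way.

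Define $b_j=e_j-\sum_{l\text{ child of }j}1/b_l$. These are the pivots of the negative of the intersection matrix. Hence $b_j>0$ and $\prod_jb_j=|H_1(M_\Gamma,\BZ)|$. Let $N_j$ be the product of the numbers $(2\pi/\varepsilon b_l)^{r/2}/\on{covol}(\kappa Y_0)$ over $l=j$ and all descendants $l$ of $j$.

Consider families of functions $\phi_\varepsilon(\bar x,\xi)$ on $Y/\kappa Y_0\times(Y\otimes\mathbb R)$, for $0<\varepsilon\le1$. We call such a family {\em admissible} if it is anti-invariant under the diagonal action of $W$, smooth in $\xi$, and each $\xi$-derivative is $O(e^{C|\xi|})$ uniformly in $\varepsilon$. We call a function of $\varepsilon$ and a regular $x$ {\em negligible} if for every $m$ it is $O(\varepsilon^me^{C\varepsilon|x|})$ for some $C$. We claim that
\begin{equation}\label{claim}
F_j(x)=N_j\,e^{\varepsilon|x|^2/2b_j}\big(\phi_{j,\varepsilon}(\bar x,\varepsilon x)+\text{negligible}\big),
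\end{equation}
where $\phi_j$ is admissible and $\phi_{j,\varepsilon}(\bar x,0)\to\bar F_j(\bar x)$ for regular $\bar x$. The theorem follows by taking $j=o$ and $x=\rho$, for $\Gamma$ and for the one-vertex graph. We prove~\eqref{claim} assuming it for the children of $j$.

{\em Step 2.} We have $\sa(x)=\phi_0(\bar x,\varepsilon x)$ with $\phi_0$ admissible. By the Weyl denominator formula,
$$\phi_0(\bar x,\xi)=\prod_{\alpha>0}2\sinh\big(\tfrac12\la\alpha,\xi\ra+\pi\sqrt{-1}\la\alpha,x\ra/\kappa\big).$$
If $\kappa$ does not divide $\la\alpha,x\ra$, the inverse of the corresponding factor is bounded together with all its derivatives.

If $\kappa$ divides $\la\alpha,x\ra$, then $s_\alpha$ fixes $\bar x$. So $\phi_{l,\varepsilon}(\bar x,\cdot)$ vanishes on the hyperplane $\la\alpha,\xi\ra=0$. We divide successively by these linear forms. Each quotient is the mean of a derivative along the perpendicular to the hyperplane, so the bounds on derivatives are preserved. The function $u/\sinh u$ has bounded derivatives.

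Thus $\phi_l/\phi_0$ is smooth and $W$-invariant, with bounds of the same kind. Hence $\psi=\phi_0\prod_l(\phi_l/\phi_0)$ is admissible. For regular $x$ we have $\sa(x)^{-1}=O(\varepsilon^{-|R|/2})$. Therefore
$$R_j(x)=\Big(\prod_lN_l\Big)e^{\varepsilon(e_j-b_j)|x|^2/2}\big(\psi_\varepsilon(\bar x,\varepsilon x)+\text{negligible}\big).$$
For regular $\bar x$ we have $\psi_\varepsilon(\bar x,0)\to\bar R_j(\bar x)$. By anti-invariance, $\psi_\varepsilon(\bar x,0)=0$ if $\bar x$ is not regular, and $\psi_\varepsilon(\bar x,\varepsilon x)=0$ if $x$ is not regular.

{\em Step 3.} In the sum defining $F_j$ we may replace $\sa(x,x')$ by $|W|q^{-(x,x')}$, since $R_j$ is anti-invariant. By Step~2 we may extend the sum of the main terms to all $x'\in Y$. The phase of $q^{e_j|x'|^2/2-(x,x')}$ depends only on $\bar x$ and $\bar x'$. After completing the square, a class $\bar x'$ contributes this phase times
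$$|W|\Big(\prod_lN_l\Big)e^{\varepsilon|x|^2/2b_j}\sum_{x'\in\bar x'}e^{-\varepsilon b_j|x'-x/b_j|^2/2}\,\psi_\varepsilon(\bar x',\varepsilon x').$$
The negligible terms, summed against the same Gaussian, remain negligible.

As a function of real $x'$, the summand has $m$-th derivatives of $L^1$-norm $O(\varepsilon^{(m-r)/2}e^{C\varepsilon|x|})$. By Poisson summation, the last sum differs by a negligible function from
$$\frac{(2\pi/\varepsilon b_j)^{r/2}}{\on{covol}(\kappa Y_0)}\ \mathbb E\,\psi_\varepsilon\big(\bar x',\ \varepsilon x/b_j+\sqrt{\varepsilon/b_j}\,\eta\big),$$
where $\eta$ is a standard Gaussian vector. So~\eqref{claim} holds with
$$\phi_{j,\varepsilon}(\bar x,\xi)=|W|\sum_{\bar x'}e^{-\frac{2\pi\sqrt{-1}}\kappa\left(e_j|x'|^2/2-(x,x')\right)}\ \mathbb E\,\psi_\varepsilon\big(\bar x',\ \xi/b_j+\sqrt{\varepsilon/b_j}\,\eta\big).$$
This family is admissible. At $\xi=0$ the expectation is $\psi_\varepsilon(\bar x',0)+O(\sqrt\varepsilon)$. By Step~2, $\phi_{j,\varepsilon}(\bar x,0)$ tends to $\bar F_j(\bar x)$.
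\end{proof}

\end{document}
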